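# Optimal Edge Covers of Crossing Supermodular Functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** How many undirected edges does it take to meet a crossing supermodular demand on the cuts of a vertex set? Benczúr and Frank [Math. Program. '99] answered this for *symmetric* demands, which describe the augmentation of undirected graphs and hypergraphs. Demands that come from directed or mixed networks are not symmetric, and the general case has remained open. We settle it:

- The optimum is the larger of two lower bounds: the classical subpartition bound, and a new weighted bound for families whose unions all have large demand. The two bounds of the symmetric theory do not suffice.
- An optimal cover can be found in deterministic polynomial time from an evaluation oracle. In particular, a mixed hypergraph can be made $k$-arc-connected with the fewest undirected edges in polynomial time.

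The proof studies the last four unmatched edge-ends of a splitting-off process. The maximal tight sets around three of them determine, for every edge already chosen, whether it is forced or can be saved.

## 1 Introduction

Let $V$ be a set of $n$ vertices. A function $p:2^V\to\mathbb Z$ with $p(\emptyset)=p(V)=0$ is *crossing supermodular* if
$$p(X)+p(Y)\le p(X\cap Y)+p(X\cup Y)\quad\text{whenever } X\cap Y\ne\emptyset \text{ and } X\cup Y\neq V .$$
An undirected multigraph on $V$ *covers* $p$ if at least $p(X)$ of its edges leave each set $X$. We study the following question.

*What is the smallest number of edges in a cover of $p$, and can such a cover be found efficiently?*

Many augmentation theorems answer special cases. They treat undirected graphs [WN87, Fra92], mixed graphs [Gus87, BFJ95] and undirected hypergraphs [BJ99]. Benczúr and Frank [BF99] solved the case of symmetric $p$. Covering by *directed* edges is understood without symmetry [FJ95].

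For undirected edges and general $p$, less is known. Nutov's $7/4$-approximation for skew-supermodular functions applies [Nut09]. Bernáth and Király [BK12] analysed the situations in which splitting-off gets stuck, and augmented mixed hypergraphs using edges together with one hyperedge. The exact problem is listed as open in [Egr].

**The Min-Max Formula.** Put $q(X)=\max\{p(X),p(V\setminus X)\}$, and let $\gamma$ be the maximum of $\sum_i q(X_i)$ over families of disjoint sets. Every cover has at least $\lceil\gamma/2\rceil$ edges. Our second bound is the following.

**Definition 1.1.** A *full family* consists of disjoint nonempty sets $K_1,\dots,K_r$ whose union is not $V$, and positive integers $c_1,\dots,c_r$, such that
$$q\Big(\bigcup_{i\in J}K_i\Big)\ \ge\ 1+\sum_{i\in J}(c_i-1)\qquad\text{for all nonempty } J\subseteq\{1,\dots,r\}.$$
Its *value* is $\sum_i c_i$. Let $\beta$ be the largest value of a full family, allowing $r=0$.

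**Theorem 1.2.** *The minimum number of edges covering a crossing supermodular function is $\max\{\lceil\gamma/2\rceil,\beta\}$.*

Unit weights give the partition bound of [BF99], which is at most $n-1$. Without symmetry, larger weights are necessary. Fix distinct $x,z\in V$, and on nonempty proper subsets let
$$p(X)=1+n\cdot\mathbf 1[x\in X]-2n\cdot \mathbf 1[z\in X].$$
Then $\gamma=3n$. However, the singletons other than $z$ form a full family of value $2n-1$, with weight $n+1$ on $x$.

**The Algorithm.** The proof of Theorem 1.2 is constructive.

**Theorem 1.3.** *Given an evaluation oracle for $p$, with values in binary, a minimum cover can be computed in deterministic polynomial time.*

A *mixed hypergraph* consists of pairs $(T,H)$ of nonempty vertex sets, called hyperarcs. Such a pair enters $X$ if $H\cap X\neq\emptyset$ and $T\not\subseteq X$. The number $\varrho(X)$ of entering hyperarcs is submodular, and $k$-arc-connectivity means $\varrho(X)\ge k$ for all nonempty proper $X$. Taking $p=k-\varrho$ gives a common generalization of the problems for mixed graphs and for hypergraphs.

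**Corollary 1.4.** *A smallest set of undirected edges that makes a mixed hypergraph $k$-arc-connected can be found in polynomial time.*

**Related Works.** We use Frank's method of fixing degrees and then splitting off [Fra92]. Undoing earlier splits is a standard device in the symmetric case [BJ99, Ber09]. That case has also been solved under partition constraints [BGS17]. If hyperedges may be added, the subpartition bound governs their total size [Szi99], and strongly polynomial algorithms are known [BCKK24].

**Future Directions.** We have not optimized the running time. We also use the supermodular inequality for all crossing pairs. It would be interesting to require it only for sets of positive demand, as is possible in the symmetric case.

## 2 Preliminaries

A vector $m:V\to\mathbb Z_{\ge0}$ is *feasible* if $m(X)\ge q(X)$ for all $X$. Place $m(v)$ *stubs* at each vertex $v$. A set contains a stub if it contains that stub's vertex.

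A *splitting* $F$ is a matching on the stubs, viewed as a multigraph with loops allowed. Unmatched stubs are *free*. Write $f(X)$ for the number of free stubs in $X$, $i(X)$ for the number of edges inside $X$, and $d(X,Y)$ for the number of edges between $X$ and $Y$. The *slack* and *co-slack* of a nonempty proper subset $X$ are
$$s(X)=m(X)-2i(X)-p(X),\qquad \bar s(X)=m(X)-2i(X)-p(V\setminus X).$$
They depend only on the edges inside $X$, and they satisfy
$$s(X)-\bar s(V\setminus X)=f(X)-f(V\setminus X).\tag{1}$$

A splitting is a *state* if all slacks and co-slacks are nonnegative. A *$k$-state* has $k$ free stubs. A $0$-state is a cover.

A set is *tight* if its slack is $0$, and *dangerous* if its slack is at most $1$. *Co-tight* and *co-dangerous* refer to $\bar s$. A pair of free stubs is *$+$blocked* if a dangerous set contains it, and *$-$blocked* if a co-dangerous set does. Such a set is a *blocker*. Adding a pair to a state gives a state exactly when the pair is unblocked.

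*Mirroring* replaces $p(X)$ by $p(V\setminus X)$. It exchanges $s$ and $\bar s$ and preserves the problem. We use every statement in its mirrored form as well.

**Lemma 2.1.** *The following hold for every splitting.*

- *(Submodularity) If $X\cap Y\ne\emptyset$ and $X\cup Y\ne V$, then*
$$s(X)+s(Y)\ge s(X\cap Y)+s(X\cup Y)+2d(X\setminus Y,Y\setminus X).$$
- *(Posimodularity) If neither of $X,Y$ contains the other, then*
$$s(X)+\bar s(Y)\ge s(X\setminus Y)+\bar s(Y\setminus X)+2f(X\cap Y)+2d(X\cap Y,V\setminus(X\cup Y)).$$

These follow by counting edges and applying the defining inequality to $X,Y$ and to $X,V\setminus Y$, respectively.

### 2.1 Essentials of Splitting-Off

In a state with $f(V)$ even, (1) and Lemma 2.1 give the following rules. We use them throughout.

- **Size.** Slack and co-slack are at least $2f(X)-f(V)$. So a blocker contains at most half of the free stubs, and two blockers sharing a free stub do not cover $V$.
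- **Nesting.** If $s(X)+\bar s(Y)<2f(X\cap Y)$, then one of $X,Y$ contains the other.
- **Filling and trimming.** Let $T$ be tight. If $T$ meets $X$ and $X\cup T\ne V$, then $s(X\cup T)\le s(X)$. If $T$ and $X$ are not nested, then $\bar s(X\setminus T)\le\bar s(X)$.
- **Removal.** Suppose dangerous sets $X_1,X_2$ and a co-dangerous set $Y$ share a free stub, and $Y$ is not nested with $X_1\cup X_2$. Then $(X_1\cup X_2)\setminus Y$ is dangerous.
- **Transfer.** Suppose adding an edge to a $6$-state gives a $4$-state in which some pair is $+$blocked. Then, in the $6$-state, either this pair is $+$blocked, or the other two remaining stubs are $-$blocked by a set with no further free stub.

The next two lemmas are discussed in Appendix A.

**Lemma 2.2.** *A state extends to a $0$-state in each of these cases:*

1. *Some tight or co-tight set contains exactly half of the free stubs.*
2. *It is a $4$-state with an unblocked pair.*
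3. *It is a $6$-state with three disjoint unblocked pairs.*

**Lemma 2.3** ([Fra92, BK12]). *Every minimal feasible vector has $m(V)=\gamma$. If a state has no unblocked pair, then $s(X),\bar s(X)\ge f(X)-1$ for all $X$.*

## 3 Technical Overview

### 3.1 From a Cover to Four Stubs

Suppose a cover has $\tau+1$ edges and $2\tau\ge\gamma$. We can delete two of its stubs and obtain a state with at most four free stubs. Both theorems then reduce to the following statement.

**Proposition 3.1.** *If a feasible vector $m$ with $m(V)=2\tau$ has a $4$-state but no $0$-state, then there is a full family of value $\tau+1$.*

**In Sections 4–9 we assume that $m$ has no $0$-state.** Thus every pair in a $4$-state is blocked, and no tight or co-tight set of a $4$-state contains two free stubs.

### 3.2 Key Insight: Three Tight Sets

Up to mirroring, three of the four free stubs lie in tight sets with dangerous pairwise unions. These sets act as probes: we measure a set $Y$ by the slack of its union with a probe.

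This measure either reveals a way to free two stubs, called a *defect*, or it orients the edges of the state. In the second case, the $\tau-2$ heads and the three chosen stubs group into the sets of a full family. Their total number is $\tau+1$.

### 3.3 Handling the Two Signs

A defect need not save an edge, because co-dangerous sets may block the freed stubs. We then move to another $4$-state, possibly mirrored. Eventually we find either the full family or a rigid configuration of four tight sets, called a *proper crown*. A proper crown that cannot be enlarged excludes all defects and also yields a full family.

### 3.4 Organization

Sections 4 and 5 develop the tools. Section 6 treats the edges outside the probes, and Section 7 selects a suitable $4$-state. Sections 8 and 9 construct the full families. Section 10 proves the theorems.

## 4 Tight-Set Tools

**Triads.** A *triad* consists of three disjoint tight sets whose pairwise unions have slack $1$, and whose union is a proper subset of slack $2$. By submodularity, no edge joins two of its members. A triad of a $4$-state is *exposed* if each member contains a free stub. Two members form a *two-sided* pair if their union is co-dangerous, and a *one-sided* pair otherwise.

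**Lemma 4.1.** *Let free stubs $x_1,x_2,x_3$ be pairwise $+$blocked, with no dangerous set containing all three. Suppose a fourth free stub lies in no dangerous set that contains two of them. Then the maximal tight sets $T_i\ni x_i$ exist, are unique, and form a triad.*

*Proof.* Take maximal dangerous sets $X_{ij}\ni x_i,x_j$. Since $s(X_{12}\cup X_{13})\ge2$, the set $T_1=X_{12}\cap X_{13}$ is tight. By filling, it contains every tight set containing $x_1$. Define $T_2,T_3$ likewise. The set $T_1$ misses $X_{23}$, as otherwise their union would be dangerous. So the $T_i$ are disjoint.

Submodularity for $X_{12}$ and $X_{13}\cup X_{23}$ gives $s(T_1\cup T_2)\le1+2-2$. Equality holds by maximality. The union of all three sets has slack at most $2$ and is not dangerous. ∎

For a triad $(C,A_1,A_2)$, the *profile* of $C$ is the function $\delta(Y)=s(Y\cup A_1)-1$ on subsets of $C$. Call $Y$ *firm* if $\delta(Y)=0$.

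**Lemma 4.2.** *For $Y,Y'\subseteq C$:*

1. *$s(Y\cup A_2)=\delta(Y)+1$ and $s(Y\cup A_1\cup A_2)=\delta(Y)+2$.*
2. *$\delta(\emptyset)=-1$, and $\delta(Y)\ge s(Y)\ge0$ if $Y\ne\emptyset$.*
3. *$\delta(Y)+\delta(Y')\ge\delta(Y\cap Y')+\delta(Y\cup Y')+2d(Y\setminus Y',Y'\setminus Y)$. In particular, if $Y,Y'$ are firm, no edge joins $Y\setminus Y'$ to $Y'\setminus Y$.*
4. *If $A\subseteq\hat A$ are tight sets missing $C$, and $s(C\cup A)=s(C\cup\hat A)=1$, then $s(Y\cup A)=s(Y\cup\hat A)$.*

*Proof.* Submodularity with $A_1\cup A_2$, and then with $C\cup A_2$, gives
$$s(Y\cup A_1)+1\ge s(Y\cup A_1\cup A_2)\ge s(Y\cup A_2)+1.$$
Item 1 follows by symmetry. For Item 2, apply submodularity to $Y\cup A_1$ and $C$. Item 3 is submodularity itself. In Item 4, one inequality is filling, and the other is submodularity for $Y\cup\hat A$ and $C\cup A$. ∎

**Frames.** In a $4$-state, a pair is $+$blocked exactly when the complementary pair is $-$blocked. Hence, of any two complementary pairs, at least one is $+$blocked. The *rank* of the state is the number of $+$blocked pairs minus three. Mirroring preserves it.

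The $+$blocked pairs contain a triangle or a three-edge star. After mirroring if necessary, they contain a triangle $x_1,x_2,x_3$. A $4$-state with such a triangle is a *frame*. Its *blocks* are the sets $T_i$ of Lemma 4.1. The fourth free stub $x_0$ lies in the *root* $R=V\setminus(T_1\cup T_2\cup T_3)$. By (1), $R$ is co-tight and each $R\cup T_i$ is co-dangerous.

**Lemma 4.3.** *In a frame, with $\{i,j,k\}=\{1,2,3\}$:*

1. *Every tight or co-tight set containing $x_i$ lies in $T_i$.*
2. *Every dangerous set containing $x_0,x_i$ contains $R$.*
3. *The pair $x_jx_k$ is $-$blocked exactly when $T_j,T_k$ is two-sided. So the rank counts the two-sided pairs of blocks.*

*Proof.* A co-tight set containing $x_i$ is nested with both $T_i\cup T_j$ and $T_i\cup T_k$, which gives Item 1. If Item 2 failed, adding $V\setminus R$ would give a proper subset with four free stubs and slack at most $3$. By Item 2, a co-dangerous set containing $x_j,x_k$ misses $R$. Nesting and trimming reduce it to $T_j\cup T_k$. ∎

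**Crowns.** We next describe what happens when one pair of tight sets fails to be dangerous.

**Lemma 4.4.** *Let $A,A',B_1,\dots,B_k$, with $k\ge2$, be disjoint tight sets of a state, and let $a\in A$ and $a'\in A'$ be free. Suppose all $A\cup B_i$ and $A'\cup B_i$ are dangerous, but $A\cup A'$ is not. Suppose their union $D\ne V$ has $f(D)=f(V\setminus D)+2$. Then $s(D)=2$, the pair $aa'$ is not $+$blocked, and $A\cup A'$ is the unique co-dangerous set containing it.*

*Proof.* Each set $E_i=A\cup A'\cup B_i$ has slack at most $2$. As $s(A\cup A')\ge2$, their union $D$ has slack at most $2$, with equality by size.

A maximal dangerous set containing $a,a'$ contains every one of our tight sets that it meets. Submodularity with $E_i$ shows that it also contains each $B_i$. This contradicts size.

The pair $aa'$ is blocked, since otherwise we could add it and apply Lemma 2.2(1) to $D$. A co-dangerous blocker is nested with every $E_i$. If it contained one $E_i$, it would contain all, again contradicting size. So it lies in $A\cup A'$, and nesting gives equality. ∎

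A *crown* is such a configuration with $k=2$ in a $6$-state, where $s(B_1\cup B_2)=1$ and the four sets contain one free stub each, denoted $a,a',b_1,b_2$. It is *proper* if neither $A\cup B_1$ nor $A\cup B_2$ is co-dangerous. Statements asserting that a crown exists allow mirroring.

**Lemma 4.5.** *In a crown:*

1. *No dangerous or co-dangerous set contains three of $a,a',b_1,b_2$.*
2. *A co-dangerous set containing one of these stubs lies in $D$. If it contains two, the union of the corresponding two sets is co-dangerous.*

*Proof.* A dangerous set with three of the stubs contains, say, $a,b_1,b_2$ but not $a'$. Intersecting with $D$ and filling makes $A\cup B_1\cup B_2$ dangerous. Posimodularity with $A\cup A'$ then makes $B_1\cup B_2$ tight, a contradiction.

Let $X$ be co-dangerous and contain one of the stubs. If $X\not\subseteq D$, posimodularity with $D$ makes $D\setminus X$ a dangerous set with three of them. So $X\subseteq D$.

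Suppose $X$ omits only the stub of the member $P$. Choose other members $P',P''$ with $P\cup P'$ and $P\cup P''$ dangerous. Then $X\setminus(P\cup P')$ is co-tight and violates nesting with $P\cup P''$. The last assertion follows by nesting and trimming. ∎

## 5 Defects

**Definition 5.1.** Let $(C,A_1,A_2)$ be a triad of a state $F$. A *defect* of $C$ consists of a firm set $B$, an edge $e=uy$ inside $B$, and a stub $v$ in $B$, such that
$$\delta_{F-e}(Y)\ge|Y\cap\{u,v\}|\qquad\text{for all nonempty }Y\subseteq B,\tag{2}$$
and one of the following holds:

- *Type I:* $v=y$.
- *Type II:* $v$ is on no edge inside $B$, and some firm set $B_0\subseteq B$ contains $y$ but not $u$.

In type II, (2) implies $v\notin B_0$.

### 5.1 Sets Without Defects

The orientation step below is in the spirit of [Fra80].

**Lemma 5.2.** *If $C$ has no defect, the edges inside $C$ can be oriented so that the following holds. Call a stub in $C$ a head unless it is the tail of one of these edges. There are disjoint subsets of $C$, called parts, that together contain all heads. Each part $K$ contains a head and no edge, and $\delta(K)$ equals the number $t(K)$ of tails in $K$.*

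*Proof.* As there is no defect of type I, every edge inside $C$ has exactly one end in some firm set. Orient it into that set. This is consistent by Lemma 4.2(3). Let $o(Y)$ count the oriented edges leaving $Y$.

We show $\delta(Y)\ge o(Y)$ for nonempty $Y$, by induction on $o(Y)$. Take an edge leaving $Y$ and a firm set $B$ that it enters. Then $d=d(Y\setminus B,B\setminus Y)\ge1$ and $o(Y)=o(Y\cap B)+o(Y\cup B)+d$. Allowing for an empty intersection,
$$\delta(Y)\ge (o(Y\cap B)-1)+o(Y\cup B)+2d\ge o(Y).$$
The function $\delta-o$ is submodular. So each head $v$ lies in a unique minimal set $K_v$ with $\delta(K_v)=o(K_v)$.

Let $B$ be the minimal firm set that contains $v$ but not the other end of its edge, if it has one. Then $K_v\subseteq B$. Suppose an edge $e$ from $u$ to $y$ lies inside $K_v$. We verify (2). It is clear when $Y$ contains both ends of $e$, or neither of $u,v$. In the other cases:

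- If $Y$ contains $v$ but not $u$, it is not firm, by the choice of $B$.
- If $Y$ contains $u$ but not $y$, then $\delta(Y)\ge o(Y)\ge1$. If also $v\in Y$, then $\delta(Y)=1$ would force $y\in K_v\subseteq Y$.

This gives a defect. Hence $K_v$ contains no edge.

The function $(\delta+2i)-t=(\delta-o)+i$ is submodular, is nonnegative on nonempty sets, and vanishes on each $K_v$. Merge intersecting sets $K_v$ to obtain the parts. ∎

### 5.2 Using a Defect

Let $(C,A_1,A_2)$ be an exposed triad of a $4$-state $F$. Put $D=C\cup A_1\cup A_2$ and $R=V\setminus D$, and let $a_i\in A_i$ and $x_0\in R$ be free. Fix a defect of $C$.

If $v=y$ or $v$ is free, put $F'=F-e$. Otherwise $v$ is on an edge $vw$ with $w\notin B\cup A_1\cup A_2$, and we put $F'=F-e-vw+yw$. The free stubs of $F'$ in $C$ are $u$, $v$ and a third stub $h$. Every superset of $B$ gains two units of slack and of co-slack.

**Lemma 5.3.**

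1. *$F'$ is a $6$-state. If $X$ meets $C$, contains some $a_i$ and avoids $x_0$, then*
$$s_{F'}(X)\ge|X\cap\{u,v,a_1,a_2\}|.\tag{3}$$
2. *After possibly exchanging the ends of $e$ in type I, $F''=F'+va_1$ is a $4$-state of rank at most $1$ in which $ua_2$ is not $+$blocked.*
3. *If $A_1,A_2$ is one-sided, there is a nonempty $Y\subseteq C$ with both $Y\cup A_i$ co-dangerous in $F'$. If some pair $C,A_j$ is also one-sided, then $F'$ has a proper crown.*

*Proof.* Write $\{i,j\}=\{1,2\}$. Filling and nesting give:

(†) In $F$, a tight set containing $a_i$ misses $C$, and a co-tight set containing $a_i$ lies in $A_i$.

Unless stated otherwise, all quantities below refer to $F'$.

*Item 1.* Submodularity with $B$ extends (2) to all nonempty $Y\subseteq C$, since $\delta(Y\cup B)\ge2=\delta(B)$. Only a set $X$ containing the new edge $yw$, with $B\not\subseteq X$, can lose slack or co-slack.

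If $X\cup B\cup A_i\ne V$ for some $i$, this union has slack at least $3=s(B\cup A_i)$ by (†). Hence $s(X)\ge s(X\cap(B\cup A_i))\ge0$. Otherwise $V\setminus X\subseteq B$ has at most three free stubs, and $s(X)\ge\bar s(V\setminus X)\ge0$.

For the co-slack, apply posimodularity with $B\cup A_i$. If $a_i\notin X$ and $k=|X\cap\{u,v\}|$, then (2) gives $\bar s(X)\ge(3-k)+2k-3\ge0$. If $a_1,a_2\in X$, then $X\setminus(B\cup A_1)$ contains $a_2$ and $w$, so it has positive co-slack by (†). Thus $\bar s(X)\ge1+2-3=0$.

For (3), size gives $s(X\cup D)\ge4=s(D)$, so $s(X)\ge s(X\cap D)$. Now fill the sets $A_i$, and use Lemma 4.2(1) and (2).

*Item 2.* Let $X$ be co-dangerous and contain $a_i$ and a free stub of $C$. Posimodularity with $D$, together with (3), gives $X\subseteq D$. If $a_j\notin X$, posimodularity with $C\cup A_j$ and (3) give $2f(X\cap C)\le1+|X\cap\{u,v\}|$. Therefore:

(‡) If $a_j\notin X$, then $X$ has exactly one free stub in $C$, this stub is $u$ or $v$, and $X\setminus(C\cup A_j)$ is co-tight.

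Neither $u$ nor $v$ is $+$blocked with $a_i$. Indeed, a blocker would contain $x_0$ by (3), and its complement would violate (‡).

We claim that $a_i$ is not $-$blocked with both $u$ and $v$. In type I, the union of the two blockers would be co-tight in $F$, contrary to (†).

In type II, we show that $va_i$ has no blocker $X$. By size and (‡), the only other free stub $X$ could contain is $a_j$. Put $W=(B\cup A_j)\setminus X$. Posimodularity for $B\cup A_j$ and $X$ must hold with equality, where $s(W)=2$ if $a_j\notin X$ and $s(W)=0$ otherwise. Moreover, $X\setminus(B\cup A_j)$ is co-tight and the edge term vanishes. So if $w$ exists, (†) gives $w\notin X$, and then $y\notin X$. If $w$ does not exist, $y=h\notin X$. Hence $e$ lies inside $W$, and $s_F(W)=s(W)-2$. This contradicts (†) or nonnegativity.

Thus $F''$ is a state, and (3) shows that $ua_2$ is not $+$blocked in it. Suppose the other five pairs are. By Lemma 4.1, the maximal tight sets $T_u,T_2,T_0$ of $u,a_2,x_0$ in $F''$ make $T_u\cup T_0$ and $T_2\cup T_0$ dangerous. By nesting, $T_0,T_2\subseteq R\cup A_2$. Also $a_1\notin T_u$, as otherwise $T_u\cup A_1\cup A_2$ would be dangerous. So both unions are dangerous in $F'$. Removing $R\cup A_1$ contradicts (3).

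*Item 3.* No set $W$ whose free stubs are $a_1,a_2$ and $k\ge1$ of $u,v$ has $\bar s(W)\le2k-1$. Such a set would lie in $D$ by nesting. Posimodularity with $C$ would make $W\setminus C$ co-dangerous, and nesting would give $W\setminus C=A_1\cup A_2$.

Consequently $hx_0$ is unblocked: the complement of a blocker would violate this observation, (3) or (‡). By Lemma 2.2(3) and the claim above, one of $u,v$ is $-$blocked with both $a_1$ and $a_2$. With the naming of Item 2, it is $u$.

Neither blocker contains both $a_1$ and $a_2$. After trimming they have the form $Y_i\cup A_i$ with $Y_i\subseteq C$, and $A_i$ is co-tight by (‡). Posimodularity with $A_1\cup A_2$ makes $Y_i$ co-tight. By filling, $Y=Y_1\cup Y_2$ is as required.

By removal, $Y\cup R$ is co-dangerous. It is not co-tight, since it has two free stubs in $F''$. So $A_i,A_j,Y,R$ is a mirrored crown. If $C,A_j$ is one-sided, this crown is proper, because $s(A_i\cup Y)\ge2$ by (3) and $s(A_i\cup R)=\bar s_F(C\cup A_j)\ge2$. ∎

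## 6 Edges Inside the Root

Fix a frame $F$. A nonempty set $Y\subseteq R$ avoiding $x_0$ is *flexible* if all three sets $Y\cup T_i$ are dangerous. By maximality of the blocks, their slack is then exactly $1$. An edge is *witnessed* if exactly one of its ends lies in some flexible set.

**Lemma 6.1.** *For every edge $e$ inside $R$, one of the following holds.*

- *(a) The edge $e$ is witnessed.*
- *(b) $F-e$ has a proper crown consisting of $T_1,T_2,T_3$ and a set containing an end of $e$.*
- *(c) There is a $4$-state of smaller rank.*
- *(d) For at least two indices $i$, $F-e+x_0x_i$ is a frame in which $T_i$ grows strictly, the other blocks are unchanged, and no one-sided pair becomes two-sided.*

*Proof.* Let $e=uv$ and work in $F-e$, where $uv$ is unblocked. Lemma 4.3 gives two facts:

- No pair $x_0x_i$ is $+$blocked.
- The pairs $ux_i$ and $vx_i$ are not blocked with the same sign. Otherwise the union of their blockers would be tight or co-tight in $F$.

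Suppose all three pairs $ux_i$ are $+$blocked. At most one triple $u,x_i,x_j$ lies in a dangerous set, since two such sets would intersect in a tight set violating Lemma 4.3(1). Apply Lemma 4.1 to the other two triples. The maximal tight set of $u$ is then flexible and avoids $v$, which is (a). So assume that neither end of $e$ is $+$blocked with all of $x_1,x_2,x_3$.

Suppose a blocker has three free stubs. Taking its complement if necessary, we may assume it is a dangerous set $W\ni u,x_1,x_2$. Posimodularity with $W$ shows that no stub of these three is $-$blocked with a free stub outside $W$, as this would give a tight set containing the other two. So $ux_3$, $vx_1$ and $x_0x_2$ are unblocked, contrary to Lemma 2.2(3).

Hence all blockers have two free stubs. Removal now takes this form: *if a stub is blocked with two stubs in one sign and with a third stub in the other sign, then the first two are blocked in the first sign.*

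By our assumption, it follows that no $x_i$ is blocked with both $u$ and $v$. Also $x_0$ is blocked with at most one $x_i$. Otherwise the complement of the union of two blockers would be tight in $F$, and would contain $e$ and some $x_k$.

By Lemma 2.2(3), the unblocked pairs do not match $\{u,v,x_0\}$ to $\{x_1,x_2,x_3\}$. By Hall's theorem, one end of $e$, say $u$, is blocked with all three $x_i$. Then $v$ is blocked with none. There are three cases.

*Only $ux_1$ is $-$blocked.* Then $ux_2$ and $ux_3$ are $+$blocked, and $ux_1$ is not. Let $Y$ be the maximal tight set of $u$. By Lemma 4.1, $T_1,Y,T_2,T_3$ is a crown. It is proper, because a $-$blocked pair $x_1x_j$ would make $ux_j$ $-$blocked by removal. This is (b).

*Exactly $ux_1$ and $ux_2$ are $-$blocked.* Say $ux_1$ is not $+$blocked. Removal shows that $x_1x_2$ is $-$blocked, that $x_3x_0$ is not $-$blocked, and that $ux_0$ is not $+$blocked. Add the edge $vx_2$. By transfer, neither $ux_1$ nor $x_1x_0$ becomes $+$blocked, and $ux_0$ does so only if $x_1x_3$ was $-$blocked. So the rank drops, which is (c).

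*All three pairs are $-$blocked.* Add any unblocked pair $x_0x_i$, and let $X_j,X_k$ be co-dangerous blockers of $ux_j,ux_k$. Their complements now show that $v,x_j,x_k$ are pairwise $+$blocked. The complement of $X_j\cup X_k$ is now tight and contains $v$ and $x_i$. So the block of $v$ strictly contains $T_i$. The other blocks avoid the new edge and are unchanged.

By transfer, $uv$ becomes $+$blocked only if $x_jx_k$ was $-$blocked. The pair $ux_j$ is $+$blocked only if it was before, and then $x_ix_k$ was $-$blocked by removal. This is (d). ∎

**Lemma 6.2.** *Given a set of witnessed edges, there are disjoint flexible sets, called satellites, with these properties.*

1. *Each given edge has an end in a satellite, and each satellite has an edge leaving it.*
2. *For each satellite $C$, at least two pairs $\{i,j\}$ satisfy the following: $(C,T_i,T_j)$ is a triad, and for every edge $g$ leaving $C$, it is exposed in the $4$-state $F-g+x_0x_k$.*
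3. *No edge joins distinct satellites $C,C'$, and $s(C\cup C'\cup T_i)=2$ for some $i$.*

*Proof.* By submodularity, intersecting flexible sets have flexible union and intersection. No edge joins the two differences of any two flexible sets. So each given edge $e$ has a unique minimal witness $B_e$.

If the end of $e$ outside $B_e$ lies in some $B_{e'}$, then $B_e\subsetneq B_{e'}$. Hence, for a maximal $B_e$, this end lies in none of the sets. Start with the sets $B_e$, and repeatedly merge two whose union is flexible. This gives Item 1. Item 3 follows from $1\le s(C\cup C'\cup T_i)\le2-2d(C,C')$.

At most one set $C\cup T_i\cup T_j$ has a dangerous superset, since two such supersets would intersect in a tight set strictly containing a block. For the other pairs, submodularity gives a triad.

Fix such a pair. If $x_0x_k$ were blocked in $F-g$, the complement of its blocker would be a blocker $X$ of $x_ix_j$ in $F$ containing an end of $g$. Each block lies in a triad with $C$, so $g$ lies inside $R$. By Lemma 4.3(2), $X$ is dangerous, and we may fill it to contain $T_i\cup T_j$. Submodularity with $C\cup T_i$ makes their intersection tight and the edge term zero. So $X$ misses $C$ and has no edge to $C$, a contradiction. ∎

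## 7 Reaching a Good Frame

In a frame of rank $1$, the block outside the two-sided pair is the *apex*. A frame is *good* if it has rank $0$, or if it has rank $1$ and its apex has no defect.

**Lemma 7.1.** *If there is a frame of rank $1$, there is a good frame or a proper crown.*

*Proof.* Let $F$ have apex $C\ni x_3$, two-sided blocks $A_i\ni a_i$, and root $R$. The stubs $x_0,a_1,a_2$ define a mirrored frame. By Lemma 4.3(1), its blocks are $A_1,A_2$ and an apex $R^*\supseteq R$.

We may assume that both $C$ and $R^*$ have defects. We may also assume that $A_2$ has no defect in the mirrored frame, since otherwise Lemma 5.3(3) applies. Use the defect of $C$ to form $F''$ as in Lemma 5.3. Its free stubs are $u,h,a_2,x_0$. The pairs $ua_2$ and $x_0a_2$ are $-$blocked, so $hx_0$ and $uh$ are $+$blocked.

*Case 1: No co-tight set of $F''$ contains $a_1$ and $a_2$.*

We first show that $a_2x_0$ is not $+$blocked in $F''$. Suppose it is. By nesting, tight sets containing $a_2$ or $x_0$ lie in $R\cup A_2$.

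- If $ha_2$ is $+$blocked, Lemma 4.1 for $h,a_2,x_0$ gives a dangerous subset of $R\cup A_2$ containing $a_2,x_0$. It is dangerous in $F$ too, contrary to rank $1$.
- Otherwise $u,h,x_0$ define a frame. Its root is co-tight and contains $a_2$, so $a_1$ lies in the block of $u$ or of $h$. Adding $A_1\cup A_2$ to this block makes $ua_2$ or $ha_2$ $+$blocked, a contradiction.

So either $F''$ has rank $0$, or it has rank $1$ and $ux_0$ is blocked with both signs. In the second case, $u,x_0,a_2$ define a mirrored frame whose apex contains $a_2$ and avoids $a_1$. By nesting the apex lies in $A_1\cup A_2$, so it is co-tight in $F$ and equals $A_2$. By Lemma 4.2(4), its profile is $Y\mapsto\bar s(Y\cup R)-1$, as it was in $F$. Thus it has no defect, and the frame is good.

*Case 2: A co-tight set $W$ of $F''$ contains $a_1$ and $a_2$.*

Unite $W$ with a co-dangerous blocker of $ua_2$, and let $X$ be the complement. Then $X$ is dangerous in $F''$, contains $h,x_0$, and avoids $u,a_1,a_2$.

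We claim $y\notin X$. In type I, $W$ contains $y=v$, as otherwise it would be co-tight in $F$. In type II, suppose $y\in X$. Then $X\cup B_0\cup A_2$ has slack at most $2$, so its complement is co-tight and contains $u,a_1$. Uniting this complement with $W$ gives a co-tight set with two free stubs, a contradiction.

Hence $h=x_3$, and $X$ is dangerous in $F$ and avoids both ends of $e$. By nesting, $R^*\subseteq X$.

The pair $x_3a_1$ is unblocked in $F-e$. A co-dangerous blocker would contradict rank $1$. A dangerous blocker, united with $X$ and $A_1\cup A_2$, would miss an end of $e$ and violate size in $F$. So $\hat F=F-e+x_3a_1$ is a $4$-state with free stubs $u,y,a_2,x_0$. By transfer, $a_2x_0$ is not $+$blocked in it.

We claim that $ua_2$ and $ya_2$ are not both $+$blocked in $\hat F$. Suppose they are. In $F-e$, a dangerous blocker of $ua_2$ would avoid $y$ and $x_0$. Intersecting it with $C\cup A_1\cup A_2$ in $F$ would give a firm set containing $u$ but not $y$. Its intersection with $B$ would contradict (2). So, by transfer, $yx_0$ has a co-dangerous blocker $Z$ in $F-e$ with no further free stub.

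In type I, the same holds for $ux_0$. The union of the two blockers is co-tight in $F$, and it contains $x_0$ and $e$. This contradicts $R^*\subseteq X$.

In type II, removal makes $Z'=(Z\cup R\cup A_2)\setminus X$ co-dangerous. It contains $y,a_2$ and avoids $u,a_1,x_3$. Apply posimodularity in $F$ to $B\cup A_1$ and $Z'$. By (2),
$$s((B\cup A_1)\setminus Z')\ge\delta(B\setminus Z')+1\ge2.$$
So equality holds and all other terms on the right of the posimodular inequality vanish. Now (2) gives $v\in Z'$, so $v$ is not free in $F$. The other end $w$ of its edge must lie in the co-tight set $Z'\setminus(B\cup A_1)\subseteq A_2$. This is impossible, and the claim follows.

If neither $ua_2$ nor $ya_2$ is $+$blocked, $\hat F$ has rank $0$. Otherwise, let $z\in\{u,y\}$ be the stub that is not $+$blocked with $a_2$. Then $z,x_0,a_2$ define a mirrored frame in which both pairs involving the block of $a_2$ are one-sided. The block of $x_0$ contains $R^*$ and inherits its defect by Lemma 4.2(4). Lemma 5.3(3) gives a proper crown. ∎

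## 8 Full Families Without a Crown

### 8.1 Construction

Consider a frame with disjoint tight sets, called *cells*, that include its blocks. Assume that:

- every edge has an end in a cell, and no edge joins two cells;
- $x_0$ lies in no cell;
- each cell $C$ has a profile $\delta_C$ from a triad, and has no defect.

Cells $C,C'$ are *linked* if $s(Y\cup C')=\delta_C(Y)+1$ for all $Y\subseteq C$, and likewise with their roles exchanged.

Apply Lemma 5.2 to every cell. Give each part $K$ the weight $c(K)$ equal to its number of heads. There is one head for each edge and one for each of $x_1,x_2,x_3$, so the total weight is $\tau+1$. Let $U\neq V$ be the union of the parts. A part with no tails is a *leaf*.

For a union $Q$ of $r(Q)$ parts, put $\omega(Q)=c(Q)-r(Q)$ and
$$\varepsilon(Q)=p(Q)-1-\omega(Q)=t(Q)+r(Q)-1-2i(Q)-s(Q).\tag{4}$$
Define $\bar\varepsilon$ in the same way from $p(V\setminus Q)$ and $\bar s(Q)$. Both functions are supermodular on intersecting pairs. The parts form a full family if every nonempty $Q$ has $\varepsilon(Q)\ge0$ or $\bar\varepsilon(Q)\ge0$.

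**Lemma 8.1.**

1. *Let $L$ be a leaf in $Q$, and suppose the cell of every part of $Q$ equals, or is linked to, that of $L$. Then $0=\varepsilon(L)\le\varepsilon(Q')\le\varepsilon(Q)$ for all unions of parts $L\subseteq Q'\subseteq Q$.*
2. *The edges inside $U$ form a forest on the parts. Each tree is firm and contains a leaf. If there are $N$ trees, then $\varepsilon(U)\le N-3$.*
3. *If $Q\ne\emptyset$ misses a union $\Lambda$ of $\lambda\ge1$ leaves, then*
$$\sum_{L\subseteq\Lambda}\varepsilon(Q\cup L)\le(\lambda-1)\varepsilon(Q)+\varepsilon(Q\cup\Lambda).$$

*Proof.* A leaf is firm, so $\varepsilon(L)=0$. Within one cell, submodularity of $\delta+2i$ gives
$$\delta(Q)+2i(Q)\le t(Q)+r(Q)-1,\tag{5}$$
and hence $\varepsilon(Q)\ge0$. For parts $K,K'$ of linked cells $C,C'$, submodularity for $K\cup C'$ and $C\cup K'$ gives $s(K\cup K')\le t(K)+t(K')+1$. So $\varepsilon(K\cup K')\ge0$. Item 1 follows by adding the sets $K\cup L$ one at a time.

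A connected component $Q$ has $i(Q)=t(Q)\ge r(Q)-1$. By (5), equality holds and $Q$ is firm. So $Q$ is a tree, and one of its parts has no tail. Since $p(U)\le m(V\setminus U)=\tau-1-t(U)$, we get $\varepsilon(U)\le r(U)-t(U)-3=N-3$.

Item 3 is repeated supermodularity. ∎

### 8.2 Correctness

**Lemma 8.2.** *Suppose every edge inside the root of a frame is witnessed. Then there is a full family of value $\tau+1$, or there is a proper crown, or the frame is not good and some $4$-state has rank at most $1$.*

*Proof.* Take as cells the blocks and the satellites of the edges inside the root. By Lemmas 6.2(2) and 4.2(1), each cell has a single profile, and each block is linked to all other cells.

Suppose a cell has a defect. Expose it, using Lemma 6.2(2) if it is a satellite. Lemma 5.3(2) gives a state of rank at most $1$. If the frame is good, both hypotheses of Lemma 5.3(3) can be met, so we get a proper crown:

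- A defective block is not an apex, so both hypotheses hold.
- For a satellite $C$, choose the pair $T_i,T_j$ to be one-sided. If both $C\cup T_i$ and $C\cup T_j$ were co-dangerous, removing $C\cup T_k$ would make this pair two-sided.

Next, suppose satellites $C,C'$ have $s(C\cup C')\ge2$. Expose $(C,T_i,T_j)$ and delete an edge leaving $C'$. Then $C,C',T_i,T_j$ is a crown. As in Lemma 4.4, $s(C\cup C'\cup T_j\cup T_k)\le2$. If $C\cup T_i$ were co-dangerous, posimodularity with this set, and then with $C\cup C'$, would make $T_j\cup T_k$ tight. The same applies to $C\cup T_j$, so the crown is proper.

In the remaining case, Lemma 6.2(3) shows that all cells are linked. By Lemma 8.1(1), $\varepsilon(Q)\ge0$ whenever $Q$ contains a leaf. If $Q$ contains none, use all $\lambda\ge N\ge3$ leaves in Lemma 8.1(3):
$$0\le(\lambda-1)\varepsilon(Q)+\varepsilon(U)\le(\lambda-1)\varepsilon(Q)+\lambda-3.$$
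So the integer $\varepsilon(Q)$ exceeds $-1$. ∎

## 9 Full Families From a Crown

**Lemma 9.1.** *If there is a proper crown, there is a full family of value $\tau+1$.*

Let $A,A',B_1,B_2$ be a proper crown in a $6$-state $F_0$, with union $D$ and remaining free stubs $z,z'$. Whenever we find a proper crown with a larger union, we restart with it. This happens at most $n$ times.

By Lemma 4.5 and filling, we may take the four sets to be maximal tight sets. Enlarging them cannot absorb $z$ or $z'$, by size and Lemma 2.2(1). Both $(A,B_1,B_2)$ and $(A',B_1,B_2)$ are triads.

### 9.1 Construction

**The frame.** The pair $a'z$ is unblocked. Lemma 4.5(2) excludes a co-dangerous blocker. For a dangerous blocker $X$, submodularity and size force $X\cup D=V$, and then $V\setminus X$ violates Lemma 4.5(1). Likewise $az$ is unblocked.

Let $F=F_0+a'z$. Its blocks are $A,B_1,B_2$. Indeed, a larger block would contain the edge $a'z$, and its intersection with $D$ would be tight in $F_0$ with two crown stubs. Filling would then contradict Lemma 4.5(1).

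The frame $F$ has rank $0$. The pairs $A,B_i$ are one-sided by properness. If $B_1\cup B_2$ were co-dangerous, posimodularity with $A\cup A'\cup B_1$ would make $A\cup A'$ dangerous.

**Edges outside the crown.** Apply Lemma 6.1 to an edge inside $V\setminus D$. Outcome (c) is impossible. In outcome (b), Lemma 4.5(2) places $A\cup A'$ inside the new crown, which is therefore larger.

In outcome (d), we can enlarge some $B_i$, say $B_1$, to a block $\tilde B$. This block misses $A'$. Otherwise it contains $A'$, and submodularity for $A\cup\tilde B$ and $A\cup A'\cup B_2$ violates size. Submodularity with $A'\cup B_1$ shows that $A'\cup\tilde B$ is dangerous and that no edge joins $A'$ to $\tilde B$. Deleting $a'z$ thus gives a larger proper crown.

So we may assume that all edges inside $V\setminus D$ are witnessed. Take as cells their satellites together with $A,A',B_1,B_2$. A satellite $C$ misses $A'$. Otherwise $C\cup A\cup A'$ is dangerous, and submodularity with $D$ gives $1+2\ge2+2$.

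**Claim 9.2.** *All pairs of cells other than $A,A'$ are linked, and no edge joins two cells.*

*Proof.* Let $C,C'$ be satellites with $s(C\cup C')\ge2$. Then $s(C\cup C'\cup A\cup B_i)\le2$. Posimodularity with $A\cup A'$ makes both sets $C\cup C'\cup B_i$ dangerous. Their union is not tight, so $C\cup C'$ is dangerous, a contradiction. Thus satellites are linked by Lemma 6.2(3).

For a satellite $C$ we have $s(C\cup A'\cup B_1)=2$. Otherwise posimodularity with $A\cup A'$ in $F_0$ makes $C\cup B_1$ tight. Suppose $s(C\cup A')\ge2$, and delete from $F_0+az$ an edge leaving $C$. Then $C,A',B_1,B_2$ is a crown, and $A\cup A'$ violates Lemma 4.5(2). So $(C,A',B_1)$ is a triad.

The remaining links come from the triads already found, and triads exclude edges between their members. An edge between $A$ and $A'$ would make $A\cup A'\cup B_1$ tight, contrary to Lemma 4.4. ∎

**Claim 9.3.** *No cell has a defect.*

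*Proof.* Suppose $C$ has one. Expose $C$ with two of the blocks of $F$, using $F_0+az$ and $B_1,B_2$ if $C=A'$. Lemma 5.3(3) gives a co-dangerous set $Y\cup B_i$ in the modified state, with $Y\subseteq C$.

If $C\notin\{A,A'\}$, posimodularity with $A\cup A'\cup B_i$ makes $A\cup A'$ dangerous, a contradiction. Otherwise take $i=1$. Submodularity gives $\bar s(A\cup A'\cup B_1)\le3+1$ in the modified state, hence at most $2$ in $F_0$. Posimodularity with $A'\cup B_2$ makes $A\cup B_1$ co-dangerous, contrary to properness. ∎

We can now apply the construction of Section 8.1.

### 9.2 Correctness

The tree $J\subseteq A$ containing $a$ is firm, so Lemma 4.4 applies to $J,A',B_1,B_2$. Its uniqueness assertion gives $J=A$. Likewise $A'$ is a single tree. By (4), $\varepsilon(A\cup A')\le-1$. Also $\bar\varepsilon(A\cup A')=0$, since nesting with $A\cup B_1$ prevents $A\cup A'$ from being co-tight.

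Call the other $N-2\ge2$ trees, and their leaves, *ordinary*. By Claim 9.2, every union of parts containing an ordinary leaf has $\varepsilon\ge0$. Let $\Lambda$ be the union of the $\lambda\ge N-2$ ordinary leaves. Lemma 8.1 gives
$$\lambda-1\ \le\ -(\lambda-1)\,\varepsilon(A\cup A')\ \le\ \varepsilon(A\cup A'\cup\Lambda)\ \le\ \varepsilon(U)\ \le\ N-3.\tag{6}$$
So equality holds throughout, and each ordinary tree has exactly one leaf. It remains to treat unions of parts inside $M=U\setminus\Lambda$.

**Claim 9.4.** *$\bar\varepsilon(M)\ge0$.*

*Proof.* Let $e$ be a tree edge entering an ordinary leaf $L$. Let $u$ be its tail, $C$ its cell, and $S$ the subtree containing $u$ after $e$ is deleted. The set $M$ is the union of $A\cup A'$ and these disjoint subtrees. As $\bar\varepsilon(A\cup A')=0$, it suffices to prove $\bar\varepsilon(A\cup A'\cup S)\ge0$.

The pair $au$ is unblocked in $F_0-e$:

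- A dangerous blocker, intersected with $C\cup A$ in $F$, would give a firm set that $e$ leaves.
- Suppose $X$ is a co-dangerous blocker. Choose $B_i\ne C$. The set $A\cup A'\cup L\cup B_i$ has slack at most $2$, and by size it is not contained in $X$. Posimodularity with $X$, followed by filling, makes $A'\cup L\cup B_i$ dangerous. Posimodularity with $A\cup A'$ then makes $L\cup B_i$ tight, contrary to $\delta_C(L)=0$.

Add $au$, and delete all edges with an end outside $U$. In this state $f(U)=f(V\setminus U)+2$. Its trees are $A\cup S$, $A'$, and the ordinary trees with $S$ removed. Each contains a free stub. By (4) and Lemma 8.1(1), they are tight, and all their pairwise unions except possibly $(A\cup S)\cup A'$ are dangerous.

This last union is not dangerous. Indeed, supermodularity with $A\cup A'\cup\Lambda$ and (6) give $\varepsilon(A\cup A'\cup S)\le-1$. By Lemma 4.4 it is co-dangerous, which is the required inequality. ∎

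Finally, let $Q\subsetneq M$ be a nonempty union of parts, and let $L$ be an ordinary leaf. Crossing supermodularity gives
$$p(V\setminus Q)\ \ge\ p(V\setminus M)+p((M\setminus Q)\cup L)-p(L)\ \ge\ 1+\omega(M)+\omega(M\setminus Q)\ \ge\ 1+\omega(Q).$$
So the parts form a full family. This proves Lemma 9.1. ∎

## 10 Proofs of the Main Theorems

**Proof of Proposition 3.1.** By Lemma 9.1, we may stop at any proper crown. While the rank is at least $2$, apply Lemma 6.1 to an unwitnessed edge inside the root. Each step lowers the rank or enlarges a block. If all these edges become witnessed, apply Lemma 8.2. So we finish or reach rank at most $1$, and by Lemma 7.1 we finish or reach a good frame.

Now apply Lemma 6.1 again, never enlarging the apex in outcome (d). The frame stays good. When all edges inside the root are witnessed, Lemma 8.2 finishes the proof. ∎

**Lemma 10.1.** *Given a cover with $\tau+1$ edges, where $2\tau\ge\gamma$, one can find a feasible $m$ with $m(V)=2\tau$ and a state with at most four free stubs.*

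*Proof.* The cover is a $0$-state for its degree vector. By Lemma 2.3, two stubs can be deleted while keeping this vector feasible. We delete them in turn.

To delete $x$, first remove its edge, if it has one. If $x$ now lies in a tight or co-tight set, submodularity and nesting give a smallest such set $T$. By feasibility after the deletion, $T$ contains an edge. Remove that edge too. Now $x$ can be deleted.

At most three stubs are free after the first deletion, and at most six after the second. Suppose there are six and all pairs are blocked. By Lemma 2.3, every blocker has exactly two free stubs. Among the three earlier free stubs, two pairs have blockers of the same sign, say $+$. Their union $X$ has slack at most $2$ and no other free stub.

The set $T$ of the second deletion now blocks the two ends of its removed edge. If $T$ is dangerous, it misses $X$, by submodularity and size. If it is co-dangerous, posimodularity and Lemma 2.3 let us replace $X$ by $X\setminus T$. So $X$ already had slack at most $2$ after the first deletion, while containing all three free stubs. This contradicts (1). Hence some pair can be added. ∎

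**Proof of Theorem 1.2.** Take a cover and a full family, and consider the graph that the cover induces on the sets $K_i$. A component $J$ contains at least $|J|-1$ edges. It sends at least $1+\sum_{i\in J}(c_i-1)$ further edges outside the family. Summing over the components gives the lower bound $\beta$.

Conversely, suppose a minimum cover has $\tau+1>\lceil\gamma/2\rceil$ edges. The state of Lemma 10.1 is a $4$-state, because a $2$-state can always be completed. Proposition 3.1 gives $\beta\ge\tau+1$. ∎

**Proof of Theorem 1.3.** Slack and co-slack are submodular on the sets that contain one prescribed nonempty set and avoid another. Submodular function minimization [Sch00] finds their minima and their extreme minimizers. This gives polynomial-time procedures for blockers, maximal tight sets, witnesses, and the defects and parts of Lemma 5.2. We store parallel edges and stubs by their multiplicities.

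Compute a minimal feasible vector by lowering one coordinate at a time. For each pair of vertices, possibly equal, add as many edges as keep the splitting a state. By Lemma 2.3, every cut then lacks at most one edge, and such a cut has free stubs on both sides. Adding a path through the vertices with free stubs gives a cover with at most $\gamma/2+n$ edges.

While the cover has more than $\lceil\gamma/2\rceil$ edges, apply Lemma 10.1 and follow the proof of Proposition 3.1. That proof examines polynomially many explicitly given states. It uses the absence of a $0$-state only through Lemma 2.2, whose conditions we can test and whose completions are explicit. So each round returns either a smaller cover or a full family proving optimality. There are at most $n+1$ rounds. ∎

## A Proofs for Preliminaries

**Proof of Lemma 2.2.** For Item 1, the given set and its complement are tight and co-tight in some order. Suppose $W$ blocks a pair with one stub on each side. Its union with the side of the same sign is a proper subset, by size. By filling, this union is a blocker with more than half of the free stubs, which is impossible. So any such pair can be added, and the hypothesis persists.

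Item 2 holds because the last two free stubs are never blocked, by size.

For Item 3, add the three edges. A set with negative slack or co-slack contains at least two of them. Its complement contains at most one, and by (1) it has the same negative value with the other sign. This is impossible. ∎

**Proof of Lemma 2.3.** The function $q$ is symmetric and *skew-supermodular*: for all $X,Y$, the sum $q(X)+q(Y)$ is at most $q(X\cap Y)+q(X\cup Y)$ or at most $q(X\setminus Y)+q(Y\setminus X)$. The first assertion is the standard degree-specification theorem for such functions [Fra92, BK12].

The second assertion is due to Bernáth and Király [BK12], and we include a proof. The function $g(X)=q(X)-d(X,V\setminus X)$ is symmetric and skew-supermodular, and $g\le f$. Suppose its maximum $P$ is at least $2$. Choose a minimal maximizer $Y$, a minimal maximizer $Z\subseteq V\setminus Y$, and a free stub in each. A blocker $X$ of this pair has $g(X)\ge f(X)-1$.

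We claim that $g(X\cup Y)=P$ and $f(X\setminus Y)=1$. This is immediate if $Y\subseteq X$. Otherwise the inequality with differences would give $g(X\setminus Y)\ge f(X)$, which is impossible. So $g(X\cap Y)+g(X\cup Y)\ge f(X)-1+P$, and the claim follows.

The maximizer $X\cup Y$ thus meets $Z$, but does not contain it because $f(Z)\ge2$. Skew-supermodularity gives a maximizer strictly inside $Z$, a contradiction. Hence $g\le1$. ∎
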